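\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathsf g}
\newcommand{\cc}{\mathsf c}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\Ha}{\dot H^\alpha}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Fl}{\operatorname{Fluct}}

\title[Gaussian fluctuations for Coulomb and Riesz gases]
{Gaussian Fluctuations for Coulomb and Super-Coulombic Riesz Gases
with Any Positive Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ confined particles in $\R^d$ with repulsion $|x|^{-s}$, where $d-2\le s<d$ and $s>0$, in the temperature scaling for which neighboring particles interact at order one. For each fixed inverse temperature below a threshold, we prove that centered linear statistics converge to a fractional Gaussian field. This holds in every dimension, for every such $s$, at the macroscale and at all mesoscales, and for all test functions in the Sobolev space of the limiting field. The central limit theorem of Peilen and Serfaty assumes the absence of a phase transition, and its other hypothesis was verified only for $d\le2$, $s<0.061$ and small mesoscales. We also obtain hyperuniformity bounds and, at every temperature, uniform bounds on the correlation functions and a central limit theorem for typical perturbations of the confinement. The proofs rest on a pointwise inequality for the density at which a particle is inserted into a configuration. It leads to a spectral gap, uniform in $N$, for the dynamics that resamples one particle at a time.
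\end{abstract}

\maketitle

\section{Introduction}

The Riesz gas is the random configuration $X_N=(x_1,\dots,x_N)\in(\R^d)^N$ with law
\begin{equation}\label{gibbs}
d\PP_{N,\beta}=\frac1{Z_{N,\beta}}\exp\Big(-\beta N^{-\frac sd}\Big(\sum_{i<j}\g(x_i-x_j)+N\sum_{i=1}^NV(x_i)\Big)\Big)dX_N,
\qquad \g(x)=\frac1{s|x|^s}.
\end{equation}
The inverse temperature $\beta>0$ does not depend on $N$. We work in the range
\begin{equation}\label{range}
d-2\le s<d,\qquad s>0,\qquad\text{and we set }\alpha=\frac{d-s}2\in(0,1].
\end{equation}
It contains all super-Coulombic gases with positive exponent, and the Coulomb gas in dimension $d\ge3$. With $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)dx$, we define $\cc>0$ by $\hat\g=\cc|\xi|^{-2\alpha}$, so that $(-\Delta)^\alpha\g=\cc\delta_0$.

Fluctuations will be measured by the Hilbert norm
\begin{equation}\label{norm}
[\varphi]^2=\frac1{\cc(2\pi)^d}\int|\xi|^{2\alpha}|\hat\varphi|^2=\int\Gamma\varphi .
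\end{equation}
Here $\Gamma\varphi=\cc^{-1}|\nabla\varphi|^2$ if $\alpha=1$, while for $\alpha<1$, $\Gamma\varphi(x)$ is a constant multiple of $\int(\varphi(x)-\varphi(y))^2|x-y|^{-d-2\alpha}dy$. We let $\Ha$ be the space of $\varphi\in L^{2d/s}$ with $[\varphi]<\infty$, and $[\cdot,\cdot]$ its scalar product. The space $C_c^\infty$ is dense in $\Ha$, we have $[\varphi(\cdot/L)]^2=L^s[\varphi]^2$, and
\begin{equation}\label{sob}
\|\varphi\|_{L^{2d/s}}\le C[\varphi],\qquad [\g*\nu,\varphi]=\int\varphi\nu\quad\text{for }\nu\in L^{2d/(2d-s)}.
\end{equation}
The formulas for $\Gamma$ show that, if $T$ is $1$-Lipschitz and $T(0)=0$,
\begin{equation}\label{markov}
[T\circ\varphi]\le[\varphi],\qquad [\varphi\psi]^2\le2\int\varphi^2\,\Gamma\psi+2\int\psi^2\,\Gamma\varphi .
\end{equation}
For a set $\Omega$ of positive measure we put
\begin{equation}\label{normO}
[\varphi]_\Omega=\min\big\{[\varphi-\psi]:\ \psi\in\Ha\text{ is constant a.e.\ on }\Omega\big\}.
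\end{equation}
Thus $[\varphi]_{\R^d}=[\varphi]$. For a regular compact set, $[\varphi]_\Omega^2$ is the energy of the $\alpha$-harmonic extension of $\varphi|_\Omega$, minimized over additive constants. The constant has to be left free because $N$ is fixed.

\subsection{The equilibrium measure}
Suppose that $V$ is continuous, tends to $+\infty$ at infinity, and that $e^{-V}$ is integrable. The following facts can be found in \cite{CGZ} and \cite[Chap.~2--3]{S24}. The energy $\frac12\iint\g(x-y)d\mu d\mu+\int Vd\mu$ has a unique minimizer $\mu_V$ among probability measures. This measure has compact support, and $\frac1N\sum\delta_{x_i}$ converges weakly to it in probability, for each $\beta>0$. When $\mu_V$ has a bounded density, the Euler--Lagrange equation provides a constant $c_V$ such that the continuous function
\begin{equation}\label{zeta}
\zeta_V=\g*\mu_V+V-c_V
\end{equation}
is nonnegative, and vanishes $\mu_V$-almost everywhere. We write $\Sigma=\{\zeta_V=0\}$.

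\subsection{Goal of the paper}
We study the centered linear statistics
\[
\Fl(\varphi)=\sum_{i=1}^N\varphi(x_i)-\E\sum_{i=1}^N\varphi(x_i)
\]
for test functions that vary on a length scale $\ell$, that is, over $L=\ell N^{1/d}$ interparticle distances. They are expected to be Gaussian and of size $L^{s/2}$ when $L$ is large.

The closest earlier work is that of Peilen and Serfaty \cite{PS}. For $d-2<s<d$ and any $\beta$, they prove local laws down to the microscale, a bound of order $L^s$ on linear statistics, and a central limit theorem (CLT) \cite[Theorems 1--3]{PS}. When $s>0$, their CLT rests on two hypotheses. The first is a differentiability property of the pressure, which expresses the absence of a phase transition and is left as an assumption. The second is a rate in a free energy expansion. They verify it for $\ell\ll N^{-s/(d(s+2))}$ and $s\le s_0$, where $s_0\approx0.0397$ if $d=1$ and $s_0\approx0.0606$ if $d=2$. They also need a connected droplet with a regular boundary, and test functions with several derivatives, supported in the bulk. Our goal is a CLT that is free of both hypotheses and covers the whole range \eqref{range}.

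Let us recall what else is known. For logarithmic gases the CLT holds at all temperatures, see \cite{J98} for $d=1$ and \cite{LS18,BBNY} for $d=2$. The recent preprint \cite{BL} on the fluid phase also concerns the planar logarithmic gas, which is outside \eqref{range}; we have not compared its methods with ours. Boursier \cite{B} proved the CLT for the Riesz gas on the circle, using the convexity that is special to dimension one. For Coulomb gases with $d\ge3$, the CLT of \cite{S23} is conditional on hypotheses of the same two kinds as in \cite{PS}. In three dimensions, Imbrie \cite{I} constructed screened high-temperature states of grand-canonical jellium by a cluster expansion, and charge fluctuations in clustering states are analyzed in \cite{MY}. These two works do not concern the confined canonical gas \eqref{gibbs}. Finally, Gaussian fluctuations \cite{DGR} and uniform functional inequalities \cite{BM,Ro} have been obtained in the mean-field regime, which corresponds to $\beta\sim N^{s/d-1}\to0$ in \eqref{gibbs}.

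\subsection{Assumptions}
We always assume the following.
\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} (Confinement): $V$ is continuous, $V\to+\infty$ at infinity, and $\int e^{-V}<\infty$.
\item\label{A2} (Bounded density): $\mu_V$ has a bounded density, also denoted $\mu_V$.
\end{enumerate}
We take $N\ge2$ large enough that $\theta:=\beta N^{1-s/d}\ge1$. In the CLT, the scale $\ell=\ell_N$ and the center $z=z_N$ satisfy one of the following conditions.
\begin{enumerate}[label=\textbf{B\arabic*}]
\item\label{B1} (Mesoscale): $\ell\to0$, $L\to\infty$ and $z\to z_*$, where $\mu_V\ge\delta$ a.e.\ on $B(z_*,\delta)$ for some $\delta>0$.
\item\label{B2} (Macroscale): $\ell=1$ and $z=0$. The set $\Sigma$ is the closure of an open set with Lipschitz boundary, not necessarily connected, and $\mu_V>0$ a.e.\ on $\Sigma$.
\end{enumerate}

\subsection{Main results}
\subsubsection{Correlation functions}
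The first result holds at every temperature.

\begin{theo}[Correlation bounds]\label{thcorr}
Assume \ref{A1}--\ref{A2}. There is $C$, depending only on $d,s,\|\mu_V\|_{L^\infty}$, such that for all $\beta>0$ and $k\le N$, the $k$-point correlation function of $\PP_{N,\beta}$ at $(y_1,\dots,y_k)$ is at most
\[
\prod_{j=1}^k\Big(e^{C(1+\beta)}Ne^{-\theta\zeta_V(y_j)}\Big).
\]
In particular, $\log\E\,e^{t\#(X_N\cap\Omega)}\le e^{C(1+\beta)}(e^t-1)N|\Omega|$ for all Borel sets $\Omega$ and all $t\ge0$.
\end{theo}

The number of points is thus controlled at all scales and across the boundary of the droplet, whereas \cite[Theorem 1]{PS} controls it in the bulk and above a minimal scale (with a better dependence on large $\beta$). For Coulomb gases, bounds of this type are due to Thoma \cite{T1,T2}.

\subsubsection{Fluctuations of linear statistics}
\begin{theo}[Spectral gap and variance bounds]\label{thvar}
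Assume \ref{A1}--\ref{A2}. There are $\beta_0>0$, depending only on $d,s,\|\mu_V\|_{L^\infty}$, and $C$, depending only on $d,s,V$, such that the following holds for $0<\beta\le\beta_0$. Every symmetric $F\in L^2(\PP_{N,\beta})$ satisfies
\begin{equation}\label{poinc}
\Var F\le2\sum_{i=1}^N\E\Var\big(F\mid(x_j)_{j\ne i}\big).
\end{equation}
Every $\varphi\in L^2(\R^d)$ satisfies
\begin{equation}\label{debye}
\Var\Fl(\varphi)\le C\int\min\big(N,\ \beta^{-1}N^{\frac sd}|\xi|^{d-s}\big)|\hat\varphi(\xi)|^2d\xi .
\end{equation}
If $\varphi\in\Ha$ and $|\varphi|\le1$, then $\log\E\,e^{\Fl(\varphi)}\le C\beta^{-1}N^{s/d}[\varphi]^2$.
\end{theo}

\begin{coro}[Hyperuniformity]\label{hyper}
Let $\beta\le\beta_0$. For any ball $B\subset\R^d$ of radius $LN^{-1/d}$ with $L\ge2$,
\[
\Var\#(X_N\cap B)\le\frac C\beta\begin{cases}L^{d-1}&\text{if }s<d-1,\\L^{d-1}\log L&\text{if }s=d-1,\\L^s&\text{if }s>d-1.\end{cases}
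\]
\end{coro}

The next theorem is our main result.

\begin{theo}[Central limit theorem]\label{thclt}
Assume \eqref{range}, \ref{A1}--\ref{A2} and $0<\beta\le\beta_0$. Assume either \ref{B1}, and set $\Omega=\R^d$, or \ref{B2}, and set $\Omega=\Sigma$. Then for every $\varphi\in\Ha$, as $N\to\infty$,
\[
\frac{\sqrt\beta}{(\ell N^{1/d})^{s/2}}\,\Fl\Big(\varphi\Big(\frac{\cdot-z}\ell\Big)\Big)
\]
converges in law to a centered Gaussian of variance $[\varphi]_\Omega^2$. The variances converge. If $\varphi$ is bounded, so do the Laplace transforms, on all of $\R$.
\end{theo}

By linearity, the convergence is joint for finitely many test functions. The mesoscopic limit is therefore the fractional Gaussian field with covariance $[\cdot,\cdot]$. In the Coulomb case, it is a multiple of the Laplacian of the Gaussian free field. The scale $L$ may diverge arbitrarily slowly, and macroscopic test functions may overlap $\partial\Sigma$. For $s>d-1$, indicators of balls belong to $\Ha$, so the theorem applies to numbers of points.

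At lower temperatures, we obtain the same limit after averaging over the potential.

\begin{theo}[Typical potentials at any temperature]\label{thgen}
Let $\beta>0$ be arbitrary and $\varphi\in C_c^\infty$. Suppose that $V_t=V+t\varphi$ satisfies \ref{A1}--\ref{A2} for all $t$ in an open interval $I$. Let $\Omega_t=\{\mu_{V_t}>0\}$, and let $\E^t$ and $\Fl^t$ refer to the gas with potential $V_t$. For every compact $I'\subset I$ and every $T>0$,
\[
\lim_{N\to\infty}\int_{I'}\sup_{|\tau|\le T}\Big|\log\E^t\exp\Big(\tau\sqrt\beta N^{-\frac s{2d}}\Fl^t(\varphi)\Big)-\frac{\tau^2}2[\varphi]_{\Omega_t}^2\Big|\,dt=0 .
\]
\end{theo}

Two differences with \cite[Theorem 3]{PS} should be kept in mind. We center by the exact expectation and do not compute its expansion. Also, we do not prove the CLT for a prescribed potential when $\beta>\beta_0$, while their conditional statement allows any $\beta$.

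\subsection{The resampling method}
We use neither transport nor free energy expansions, and no result of \cite{PS} is needed. Instead, we remove one particle and draw it again from its conditional law. This dynamics obeys a Bochner identity of the kind developed in \cite{KL,BCDP}. Its form at fixed $N$ is close to the local-to-global arguments for simplicial complexes \cite{O}. The curvature term is the quadratic form of the kernel $K=1-e^{-\beta\g}$. Kondratiev, Kuna and Ohlerich \cite{KKO} observed, for birth-and-death dynamics, that a positive definite $K$ gives a spectral gap however large $\int K$ is, and they also studied perturbations of this situation. We borrow their idea.

Our $K$ is a positive definite kernel minus a kernel of small integral. The difficulty is that the error is weighted by the density $r(y;\omega)$ at which a particle is inserted into the configuration $\omega$, and $r$ is very large inside holes. The new ingredient, Proposition~\ref{reloc}, bounds $r(y;\omega)$ for \emph{every} $\omega$ by an average of $r(\cdot;\omega)$, with weights that sum to at most one over the particles. It is a screened mean value inequality, in the spirit of Thoma's isotropic averaging \cite{T1,T2}. It lets us absorb the error into the second-order term of the Bochner identity.

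The positive part of the curvature then bounds the variance of a linear statistic from above, with the sharp constant. A matching lower bound follows from the Cauchy--Schwarz inequality with a trial observable, as in Mermin's argument \cite{M}. Both bounds survive the exponential tilts that are classically used to compute the Laplace transform \cite{J98}, and this gives the CLT.

\subsection{Plan of the paper}
Section~\ref{s2} proves the relocation inequality and Theorem~\ref{thcorr}. Section~\ref{s3} proves Theorem~\ref{thvar}. Section~\ref{s4} identifies the mean density, and Section~\ref{s5} gives the lower bound on the variance. Theorems~\ref{thclt} and~\ref{thgen} are proved in Section~\ref{s6}.

\section{Splitting and the relocation inequality}\label{s2}

In this section $\beta>0$ is arbitrary.

\subsection{Blow-up}
Let $R=N^{1/d}$. We identify a configuration $\omega$ with its counting measure. Thus $\omega(f)=\sum_{x\in\omega}f(x)$, $|\omega|$ is the number of points, and $\omega\pm x$ is obtained by adding or removing the point $x$. We write $\langle f,f'\rangle=\int ff'$.

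Given constants $\Lambda,M$, we call a pair of functions $(\mu,m)$ \emph{admissible} if
\begin{equation}\label{adm}
0\le\mu\le m\le\Lambda,\qquad\int\mu=N,\qquad\int m\le MN .
\end{equation}
The associated law of $N$ points $X$ is $d\PP=Z^{-1}W(X)dX$, where for any finite configuration
\[
W(\omega)=\prod_{x\in\omega}m(x)e^{\beta\g*\mu(x)}\prod_{\{x,y\}\subset\omega}e^{-\beta\g(x-y)} .
\]

\begin{lem}\label{blow}
Assume \ref{A1}--\ref{A2}, and let $f$ be measurable with $|f|\le1$. The law of $X=RX_N$, reweighted by $e^{X(f)}$ and normalized, is associated with an admissible pair, with $\Lambda=e^2\|\mu_V\|_{L^\infty}$ and $M=\Lambda\int e^{-\zeta_V}$.
\end{lem}

\begin{proof}
Take $\mu=\mu_V(\cdot/R)$ and $m=\|\mu_V\|_{L^\infty}\exp(1+f-\theta\zeta_V(\cdot/R))$. By \eqref{zeta} and scaling, $\theta V(\cdot/R)=\theta\zeta_V(\cdot/R)-\beta\g*\mu+\theta c_V$, which identifies the law. The bounds \eqref{adm} hold because $\zeta_V\ge0$, $\zeta_V=0$ $\mu_V$-a.e., and $\theta\ge1$.
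\end{proof}

From now on we work with an arbitrary admissible pair. Splitting the convolution at distance $R$ gives
\begin{equation}\label{gm}
\|\g*m\|_{L^\infty}\le C(d,s,\Lambda,M)N^{1-\frac sd}.
\end{equation}

\subsection{Adding and removing particles}
Define
\[
u_\omega=\beta\g*(\mu-\omega),\qquad r(x;\omega)=m(x)e^{u_\omega(x)},\qquad K=1-e^{-\beta\g}.
\]
Then $W(\omega+x)=W(\omega)r(x;\omega)$, $r(\cdot;\omega)\in L^1\cap L^\infty$, and $0\le K\le\min(1,\beta\g)$. The weight for inserting two points is the symmetric function
\[
\pi(x,y;\eta)=r(x;\eta)r(y;\eta+x)=r(x;\eta)r(y;\eta)(1-K(x-y)).
\]
For a function $G$ of $N-k$ points, set
\[
\E_kG=\frac{N!}{(N-k)!\,Z}\int_{(\R^d)^{N-k}}G(\omega)W(\omega)d\omega .
\]
Thus $\E_0=\E$ is the expectation under $\PP$. The other $\E_k$ are integrals against finite measures, whose masses will play no role. Exchangeability gives the Georgii--Nguyen--Zessin formula
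\begin{equation}\label{gnz}
\E_k\sum_{x\in\omega}G(x;\omega-x)=\E_{k+1}\int r(x;\eta)G(x;\eta)dx .
\end{equation}
The correlation functions of $\PP$ are $\rho_k(Y)=\E_k[W(\omega+Y)/W(\omega)]$. We write
\[
\rho(x)=\rho_1(x)=\E_1r(x;\omega),\qquad\tilde\rho(x,y)=\E_2[r(x;\eta)r(y;\eta)],
\]
so that $\rho_2(x,y)=\E_2\pi(x,y;\eta)=(1-K(x-y))\tilde\rho(x,y)$.

\subsection{The screened potential}
Let $p_t$ be the probability density with $\hat p_t=e^{-t|\xi|^{2\alpha}}$. Then $\g=\cc\int_0^\infty p_tdt$. We set
\[
\bar\g=p_1*\g=\cc\int_1^\infty p_tdt,\qquad U_\omega=p_1*u_\omega=\beta\bar\g*(\mu-\omega).
\]
The function $\bar\g$ belongs to $\Ha$ and is bounded with all its derivatives. Moreover $\g-\bar\g$ is nonnegative and has integral $\cc$. Therefore
\begin{equation}\label{uU}
u_\omega\le U_\omega+\beta\cc\Lambda,\qquad0\le U_\omega-U_{\omega+x}\le\beta\|\bar\g\|_{L^\infty}.
\end{equation}

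\begin{lem}\label{screen}
For each $y\in\R^d$ there are a continuous function $w_y$ and a constant $c_y\ge0$ such that
\begin{equation}\label{weq}
w_y=c_y+\beta\g*\big(p_1(\cdot-y)-mw_y\big),\qquad\int mw_y=1,\qquad0\le w_y\le w_*,
\end{equation}
where $w_*=C(d,s,\Lambda)(1+\beta)$.
\end{lem}

\begin{proof}
We minimize, over $(v,c)\in\Ha\times\R$, the functional
\[
\frac1{2\beta}[v]^2+\frac12\int m(v+c)^2-\int p_1(\cdot-y)(v+c).
\]
By \eqref{sob}, it is continuous, coercive and strictly convex. By \eqref{markov}, it does not increase when $(v,c)$ is replaced by $(|v+c|-|c|,|c|)$. The unique minimizer therefore satisfies $c\ge0$ and $w:=v+c\ge0$. The Euler--Lagrange equations are the two identities in \eqref{weq}. The first shows that $w\le c+\beta\|\bar\g\|_{L^\infty}$. Hence $mw\in L^1\cap L^\infty$, and $w$ has a continuous version for which that identity holds everywhere. Integrating it against $m$ gives
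\[
c\int m\le1+\beta\|\g*m\|_{L^\infty}\le1+C\beta\Big(\Lambda+\int m\Big).
\]
Since $\int m\ge1$, this bounds $c$. We note that the minimizer depends continuously on $y$, so $w_y(y')$ is jointly measurable.
\end{proof}

\begin{prop}[Relocation inequality]\label{reloc}
There are functions $q_y(y';\omega)\in[0,1]$ and a constant $A=e^{C(d,s,\Lambda)(1+\beta)}$ with the following properties. For every $y$ and every finite configuration $\omega$,
\begin{equation}\label{sumq}
\sum_{y'\in\omega}q_y(y';\omega-y')\le1 .
\end{equation}
If $|\omega|\le N$, and $\eta$ is either $\omega$ or $\omega$ with one point removed, then
\begin{equation}\label{rel}
\max\big(e^{u_\eta(y)},e^{U_\eta(y)}\big)\le A\int q_y(y';\omega)r(y';\omega)dy' .
\end{equation}
\end{prop}

\begin{proof}
Write $w=w_y$, and set $q_y(y';\omega)=e^{1-w_*}w(y')e^{-\omega(w)}$. The sum in \eqref{sumq} is at most $\omega(w)e^{1-\omega(w)}\le1$. Applying this to $\omega+y'$ shows that $q_y\le1$.

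By \eqref{weq} and the symmetry of $\g$,
\[
U_\omega(y)-\int mw\,u_\omega=\int(w-c_y)\,d(\mu-\omega)=\int w\mu-\omega(w)-c_y(N-|\omega|)\le1-\omega(w).
\]
The last step uses $\mu\le m$, $w\ge0$ and $c_y\ge0$. Since $mw$ is a probability density, Jensen's inequality yields
\[
e^{U_\omega(y)}\le e^{1-\omega(w)}\int mw\,e^{u_\omega}=e^{w_*}\int q_y(y';\omega)r(y';\omega)dy'.
\]
Together with \eqref{uU}, this proves \eqref{rel}.
\end{proof}

We record two consequences. First, \eqref{rel} with $\omega=\eta+x$ gives, for $|\eta|=N-2$,
\begin{equation}\label{rr}
r(x;\eta)r(y;\eta)\le Am(y)\int\pi(x,y';\eta)q_y(y';\eta+x)dy'.
\end{equation}
Second, for $G\ge0$, the identity $\pi(x,y';\eta)=r(y';\eta)r(x;\eta+y')$, together with \eqref{gnz} and \eqref{sumq}, gives
\begin{multline}\label{back}
\E_2\int\pi(x,y';\eta)q_y(y';\eta+x)G(\eta+y')dy'\\
=\E_1\Big[r(x;\omega)G(\omega)\sum_{y'\in\omega}q_y(y';\omega+x-y')\Big]\le\E_1[r(x;\omega)G(\omega)].
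\end{multline}

\subsection{Proof of Theorem \ref{thcorr}}
Let $|Y|=k-1$. We apply \eqref{rel} to $\omega+Y$, and then use \eqref{gnz} and \eqref{sumq}:
\begin{align*}
\rho_k(Y+y)&=\E_k\Big[\frac{W(\omega+Y)}{W(\omega)}r(y;\omega+Y)\Big]
\le Am(y)\,\E_k\int\frac{W(\omega+Y+y')}{W(\omega)}q_y(y';\omega+Y)dy'\\
&=Am(y)\,\E_{k-1}\Big[\frac{W(\omega+Y)}{W(\omega)}\sum_{y'\in\omega}q_y(y';\omega+Y-y')\Big]\le Am(y)\rho_{k-1}(Y).
\end{align*}
Similarly, \eqref{rr} and \eqref{back} with $G=1$ give $\tilde\rho(x,y)\le Am(y)\rho(x)$. By induction,
\begin{equation}\label{ruelle}
\rho_k(y_1,\dots,y_k)\le\prod_{j=1}^kAm(y_j),\qquad\tilde\rho(x,y)\le A^2m(x)m(y).
\end{equation}
Lemma~\ref{blow} with $f=0$ now gives the first claim of the theorem. The second follows by expanding $\prod_i(1+(e^t-1)\mathbf 1_\Omega(x_i))$. \qed

\section{The spectral gap and the proof of Theorem \ref{thvar}}\label{s3}

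In this section $\beta\le1$, and constants depend only on $d,s,\Lambda,M$.

\subsection{Decomposition of the kernel}
\begin{lem}\label{kernel}
We have $K=K_0-J$, where $J\ge0$ is even, $\int J\le C\beta$, and
\[
\hat K_0(\xi)=\beta\cc|\xi|^{-2\alpha}(1-e(\xi)),\qquad|e(\xi)|\le C\beta,\qquad\lim_{\xi\to0}e(\xi)=0 .
\]
Here $C$ depends only on $d$ and $s$.
\end{lem}

\begin{proof}
Let $\Psi(t)=t-1+e^{-t}$, so that $K=\beta\g-\Psi(\beta\g)$ and $0\le\Psi(t)\le\min(t,t^2/2)$ for $t\geq 0$. Let $0\le\chi\le1$ be smooth, radial, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Set $J=\chi\Psi(\beta\g)\le\beta\chi\g$. Then
\[
K_0=\beta\g-\sum_{j\ge0}J_j,\qquad J_j=\big(\chi(2^{-j-1}\cdot)-\chi(2^{-j}\cdot)\big)\Psi(\beta\g).
\]
For $|x|\ge1$ we have $|\nabla^k\Psi(\beta\g)|\le C_k\beta^2|x|^{-2s-k}$. Integration by parts gives $|\hat J_j(\xi)|\le C\beta^22^{j(d-2s)}(1+2^j|\xi|)^{-d}$, that is,
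\[
|\xi|^{2\alpha}|\hat J_j(\xi)|\le C\beta^2\,2^{-js}\,\frac{(2^j|\xi|)^{2\alpha}}{(1+2^j|\xi|)^d}.
\]
The fraction is at most $1$ and tends to $0$ with $\xi$. Since $s>0$, we can sum over $j$ and use dominated convergence.
\end{proof}

We fix $\beta_0=\beta_0(d,s,\Lambda)\le1$ so small that, for $\beta\le\beta_0$,
\begin{equation}\label{beta0}
|e|\le\tfrac12,\qquad2A\Lambda\int J\le\tfrac12 .
\end{equation}

\subsection{The Bochner inequality}
For a symmetric function $F$ of $N$ points, define
\[
\bar F(\omega)=\frac{\int r(x;\omega)F(\omega+x)dx}{\int r(x;\omega)dx},\qquad a(x;\omega)=F(\omega+x)-\bar F(\omega),\qquad\LL F(X)=\sum_{x\in X}a(x;X-x).
\]
Note that $\bar F(X-x_i)$ is the conditional expectation of $F$ given $(x_j)_{j\ne i}$. Hence $\LL$ is a bounded, nonnegative, self-adjoint operator on the symmetric functions in $L^2(\PP)$. Its kernel consists of the constants, because $\PP$ is equivalent to a product measure. By \eqref{gnz},
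\[
\DD(F):=\E[F\LL F]=\sum_i\E\Var\big(F\mid(x_j)_{j\ne i}\big)=\E_1\int r\,a^2 .
\]
For $|\eta|=N-2$ we also define
\[
b(x;\eta)=\bar F(\eta+x)-c(\eta),\qquad\text{with $c(\eta)$ chosen so that }\int r(x;\eta)b(x;\eta)dx=0 .
\]
Under $\E_2$ we omit the argument $\eta$ in $r$, $b$ and $\pi$.

\begin{prop}\label{bochner}
If $\beta\le\beta_0$ and $F$ is bounded and symmetric, then
\begin{equation}\label{boch}
\E(\LL F)^2\ge\tfrac12\DD(F)+\E_2\langle rb,K_0*(rb)\rangle .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: the identity.} Expanding the square and applying \eqref{gnz} twice, we get
\[
\E(\LL F)^2=\DD(F)+\E_2\iint\pi(x,y)\,a(x;\eta+y)\,a(y;\eta+x)\,dxdy .
\]
The function
\[
S(x,y)=a(x;\eta+y)-b(x)=F(\eta+x+y)-\bar F(\eta+x)-\bar F(\eta+y)+c(\eta)
\]
is symmetric in $x$ and $y$. The definition of $\bar F$ gives
\begin{equation}\label{orth}
\int\pi(x,y)\big(S(x,y)+b(x)\big)dx=r(y)\int r(x;\eta+y)a(x;\eta+y)dx=0 .
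\end{equation}
Multiplying by $b(y)$, integrating, and using $\int rb=0$, we find
\[
\iint\pi S\,b(x)=\iint\pi S\,b(y)=-\iint\pi\,b(x)b(y)=\langle rb,K*(rb)\rangle .
\]
We expand $(S+b(x))(S+b(y))$ and obtain
\begin{equation}\label{ident}
\E(\LL F)^2=\DD(F)+\E_2\iint\pi S^2+\E_2\langle rb,K*(rb)\rangle .
\end{equation}

\textbf{Step 2: absorbing $J$.} For every $y'$ we have $b(x)^2\le2a(x;\eta+y')^2+2S(x,y')^2$. We use this bound, along with $2b(x)b(y)\le b(x)^2+b(y)^2$ and \eqref{rr}:
\begin{align*}
\E_2\langle rb,J*(rb)\rangle&\le\E_2\iint J(x-y)r(x)r(y)b(x)^2dxdy\\
&\le2A\Lambda\iint J(x-y)\,\E_2\int\pi(x,y')q_y(y';\eta+x)\big(a(x;\eta+y')^2+S(x,y')^2\big)dy'dxdy\\
&\le2A\Lambda\Big(\int J\Big)\Big(\DD(F)+\E_2\iint\pi S^2\Big).
\end{align*}
In the last line we applied \eqref{back} with $G=a(x;\cdot)^2$ to the first term, and $q_y\le1$ to the second. Inserting this bound into \eqref{ident} and using \eqref{beta0} proves \eqref{boch}.
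\end{proof}

Since $\hat K_0\ge0$ and bounded functions are dense, \eqref{boch} implies $\LL^2\ge\frac12\LL$. The spectrum of $\LL$ therefore avoids $(0,\frac12)$, which means that
\begin{equation}\label{gap}
\Var F\le2\DD(F).
\end{equation}
For $F=X(\varphi)$, the function $a(\cdot;\omega)$ is $\varphi$ minus its mean with respect to $r(\cdot;\omega)$. Hence
\begin{equation}\label{L2}
\Var X(\varphi)\le2\int\rho\varphi^2\le2A\int m\varphi^2 .
\end{equation}

\subsection{The sharp upper bound}
Set $\|\varphi\|_*^2=(2\pi)^{-d}\int|\hat\varphi|^2/\hat K_0$. By \eqref{beta0}, $\frac23[\varphi]^2\le\beta\|\varphi\|_*^2\le2[\varphi]^2$.

\begin{prop}\label{upper}
If $\beta\le\beta_0$ and $\varphi\in\Ha$, then
\begin{equation}\label{up}
\Var X(\varphi)\le\big(1+CN^{-\frac s{2d}}\big)\|\varphi\|_*^2\le\frac C\beta[\varphi]^2 .
\end{equation}
Consequently, if $N,L\to\infty$ with $\beta,\Lambda,M$ fixed, then for any centers $y_N$,
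\begin{equation}\label{limsup}
\limsup\ \beta L^{-s}\Var X\Big(\varphi\Big(\frac{\cdot-y_N}L\Big)\Big)\le[\varphi]^2 .
\end{equation}
\end{prop}

\begin{proof}
At fixed $N$, both sides of \eqref{up} are continuous on $\Ha$, by \eqref{L2} and \eqref{sob}. We may thus assume $\varphi\in C_c^\infty$.

\textbf{Step 1: duality.} Let $F$ be bounded and symmetric. By \eqref{gnz},
\[
(N-1)\E[X(\varphi)\LL F]=(N-1)\E_1\int ra\varphi=\E_2\iint\pi(x,y)\big(S(x,y)+b(x)\big)\varphi(x).
\]
By \eqref{orth} with $x$ and $y$ exchanged, we may replace $S$ by $-b(y)$ in the last integral. The symmetry of $\pi$ and the relation $\int rb=0$ then show that it equals
\[
\E_2\iint\pi(x,y)b(x)(\varphi(x)-\varphi(y))=\E_2\int r(y)\langle rb,\varphi-\psi_y\rangle dy,\qquad\psi_y:=K(\cdot-y)\big(\varphi-\varphi(y)\big).
\]
We have $|\langle rb,\psi\rangle|\le\langle rb,K_0*(rb)\rangle^{1/2}\|\psi\|_*$ for $\psi\in\Ha$. The Cauchy--Schwarz inequality for $\E_2$, together with \eqref{boch} and \eqref{ruelle}, gives
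\begin{equation}\label{dual}
(N-1)\big|\E[X(\varphi)\LL F]\big|\le\|\LL F\|_{L^2(\PP)}\Big(\|\varphi\|_*\Big(\iint\tilde\rho\Big)^{1/2}+A\int m(y)\|\psi_y\|_*dy\Big).
\end{equation}

\textbf{Step 2: the two terms.} Since $\tilde\rho=\rho_2+K\tilde\rho$, the bounds \eqref{ruelle} and \eqref{gm} yield $\iint\tilde\rho\le N^2+CN^{2-s/d}$.

The function $1-e^{-\g}$ is smooth, and its derivatives of order $k$ are $O(|x|^{-s-k})$. Its dyadic piece at distance $2^j$ has norm $O(2^{-js/2})$ in $\Ha$. By scaling, $[K]^2=\beta[1-e^{-\g}]^2\le C$. Next, \eqref{markov} gives
\[
[\psi_y]^2\le2\int K(x-y)^2\,\Gamma\varphi(x)dx+4\int\big(\varphi(x)^2+\varphi(y)^2\big)\Gamma K(x-y)dx .
\]
We integrate against $m(y)$, and use $K^2\le\g$ and the inequalities of H\"older and Young:
\[
\int m(y)[\psi_y]^2dy\le2\|\g*m\|_{L^\infty}[\varphi]^2+8[K]^2\|m\|_{L^{d/(d-s)}}\|\varphi\|_{L^{2d/s}}^2\le CN^{1-\frac sd}[\varphi]^2 .
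\]
Since $\int m\le MN$, it follows that $\int m(y)\|\psi_y\|_*dy\le CN^{1-s/(2d)}\|\varphi\|_*$.

\textbf{Step 3: conclusion.} The functions $\LL F$, with $F$ bounded, are dense among the symmetric functions of mean zero. So \eqref{dual} implies \eqref{up}. Finally,
\[
\beta L^{-s}\|\varphi(\cdot/L)\|_*^2=\frac1{\cc(2\pi)^d}\int\frac{|\xi|^{2\alpha}|\hat\varphi|^2}{1-e(\xi/L)}\longrightarrow[\varphi]^2
\]
by dominated convergence, which gives \eqref{limsup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thvar} and Corollary \ref{hyper}]
We use Lemma~\ref{blow}. Inequality \eqref{poinc} is \eqref{gap}. For \eqref{debye}, split the blown-up test function in Fourier space at $|\xi|^{2\alpha}=\beta$. Apply \eqref{up} to the low frequencies and \eqref{L2} to the high ones, and scale back.

If $|\varphi|\le1$ and $0\le t\le1$, the second derivative of $t\mapsto\log\E e^{t\Fl(\varphi)}$ is a variance under one of the reweighted laws of Lemma~\ref{blow}. By \eqref{up} it is at most $C\beta^{-1}N^{s/d}[\varphi]^2$. Integrating twice gives the last claim of the theorem.

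The indicator of a ball of radius $L$ satisfies $|\hat{\mathbf 1}(\xi)|^2\le CL^{2d}(1+L|\xi|)^{-d-1}$. By \eqref{debye}, the number variance is thus at most $C\beta^{-1}\big(L^s+L^{d-1}\int_{1/L}^\infty\min(1,t^{d-s})t^{-2}dt\big)$. This is the corollary.
\end{proof}

\section{The mean density}\label{s4}

From now on, constants may also depend on $\beta$, $V$, $\delta$ and the test functions, but not on $N$. We show that the particles fill space at the scale of observation.

\begin{prop}\label{mean}
Let $\beta\le\beta_0$, and consider any sequence of laws as in Lemma~\ref{blow}. Under \ref{B1} or \ref{B2}, the functions $(\rho-\mu)(Rz+L\,\cdot)$ tend to $0$ weak-$*$ in $L^\infty(\R^d)$.
\end{prop}

\begin{proof}
Let $\bar U=\E U_X=\beta\bar\g*(\mu-\rho)$ and $v=\sup\bar U-\bar U\ge0$. These functions are smooth, with bounded derivatives. Recall that $\rho\le C$ by \eqref{ruelle}. Since $\bar\g-p_t*\bar\g=\cc\int_1^{1+t}p_\tau d\tau$, we have
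\begin{equation}\label{veq}
(-\Delta)^\alpha v=\beta\cc\,p_1*(\rho-\mu),\qquad|v-p_t*v|=|\bar U-p_t*\bar U|\le Ct .
\end{equation}

\textbf{Step 1: we have $\rho v\le Cm$.} Fix $x,y$ and let $G(\omega)=U_\omega(x)-U_\omega(y)$. Its mean under $\PP$ is $\gamma=\bar U(x)-\bar U(y)$. Since $\bar\g\in\Ha$, \eqref{up} gives $\E|G(X)-\gamma|\le C$. We use the bound $\gamma\le e^{G(\omega)}+|G(\omega)-\gamma|$, and the bound $r(y;\omega)\le Cm(y)e^{U_\omega(y)}$ from \eqref{uU}, to get
\[
\rho(y)\gamma\le Cm(y)\Big(\E_1e^{U_\omega(x)}+\E_1\big[e^{U_\omega(y)}|G(\omega)-\gamma|\big]\Big).
\]
By \eqref{rel}, \eqref{gnz} and \eqref{sumq}, the first term in the parentheses is at most $A$. Adding a point changes $G$ by at most $C$. So, by the same three relations, the second term is at most
\[
A\,\E_1\int r(y';\omega)q_y(y';\omega)\big(|G(\omega+y')-\gamma|+C\big)dy'\le A\big(\E|G(X)-\gamma|+C\big)\le C .
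\]
Taking the supremum over $x$ proves the claim.

\textbf{Step 2: we have $\sup v=o(R^{2\alpha})$.} Since $\int\rho=\int\mu$, Step 1 gives
\[
\beta\langle\rho-\mu,\bar\g*(\rho-\mu)\rangle=\int v(\rho-\mu)\le CN .
\]
The kernel $\bar\g$ is positive definite, and $\langle p_t,\bar\g*p_t\rangle\le\langle p_t,\g*p_t\rangle=Ct^{-s/(2\alpha)}$. The Cauchy--Schwarz inequality gives $|p_t*\bar U|\le CN^{1/2}t^{-s/(4\alpha)}$. Taking $t=\varepsilon R^{2\alpha}$ in \eqref{veq}, we obtain $|\bar U|\le C\varepsilon R^{2\alpha}+C_\varepsilon R^\alpha$ for every $\varepsilon>0$. This proves the claim.

\textbf{Step 3: under \ref{B1}, $v\le C$ on $B(Rz_*,\delta R/4)$ for large $N$.} Let $0\le\chi\le1$ be smooth, equal to $0$ on $B(z_*,\delta/4)$ and to $1$ outside $B(z_*,\delta/2)$. It suffices to bound $v-(\sup v)\chi(\cdot/R)$ from above. If this function is positive somewhere, it attains its maximum at some $x_*\in B(Rz_*,\delta R/2)$. Its fractional Laplacian is nonnegative at $x_*$. By \eqref{veq} and Step 2,
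\[
p_1*\rho(x_*)\ge p_1*\mu(x_*)-o(1)\ge\delta/2 .
\]
Since $\rho\le C$, there are $T$ independent of $N$ and a point $y\in B(x_*,T)$ with $\rho(y)\ge\delta/4$. Step 1 gives $v(y)\le C$.

Next, $p_1(x_*-\cdot)\le C_Tp_2(y-\cdot)$. For $\alpha=1$ this is explicit. For $\alpha<1$ it holds because $p_1$ and $p_2$ are both comparable to $(1+|x|)^{-d-2\alpha}$ \cite{BG}. Using $v\ge0$ and \eqref{veq}, we conclude that
\[
v(x_*)\le p_1*v(x_*)+C\le C_T\,p_2*v(y)+C\le C_T(v(y)+C)+C\le C .
\]

\textbf{Step 4: conclusion.} Let $f\in C_c^\infty$ and $f_L=f((\cdot-Rz)/L)$. We have $\|p_1*f_L-f_L\|_{L^1}=o(L^d)$. By \eqref{veq},
\[
\beta\cc\int f_L(\rho-\mu)=\int v\,(-\Delta)^\alpha f_L+o(L^d).
\]
Recall that $|(-\Delta)^\alpha f(x)|\le C(1+|x|)^{-d-2\alpha}$. Under \ref{B2}, we have $L=R$, and the last integral is $o(R^{2\alpha})R^{d-2\alpha}$ by Step 2. Under \ref{B1}, the ball of Step 3 contributes $O(L^{d-2\alpha})$, and its complement contributes $o(R^{2\alpha})L^dR^{-2\alpha}$. In both cases the total is $o(L^d)$. Since $\rho-\mu$ is uniformly bounded, the proposition follows.
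\end{proof}

\section{The lower bound on the variance}\label{s5}

\begin{prop}\label{lower}
Fix $\beta>0$, $\Lambda$ and $M$. Consider a sequence of admissible pairs and of scales $L\to\infty$ such that, weak-$*$ in $L^\infty$,
\begin{equation}\label{lln}
\rho(L\,\cdot)\to\varrho,\qquad\rho_2(L\,\cdot,L\,\cdot)\to\varrho\otimes\varrho .
\end{equation}
Suppose that $\Omega=\{\varrho>0\}$ has positive measure. Then for all $\varphi\in C_c^\infty$,
\[
\liminf\ \beta L^{-s}\Var X(\varphi(\cdot/L))\ge[\varphi]_\Omega^2 .
\]
\end{prop}

\begin{proof}
\textbf{Step 1: the trial observable.} Let $f_0$ be bounded, supported in a ball $B_0$ with $\int_{B_0}\varrho>0$, and such that $\nu:=f_0\varrho$ has integral zero. Put $f=f_0(\cdot/L)$, $\varphi_L=\varphi(\cdot/L)$ and $B=LB_0$. For large $N$ we have $\int_Bm>0$, so we can define
\[
\bar f(\omega)=\frac{\int_Br(x;\omega)f(x)dx}{\int_Br(x;\omega)dx},\qquad Y=\sum_{x\in X\cap B}\big(f(x)-\bar f(X-x)\big).
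\]
For $|\eta|=N-2$, set $f^\circ=\mathbf 1_B(f-\bar f(\eta))$ and $\kappa(y)=\bar f(\eta)-\bar f(\eta+y)$. These functions are uniformly bounded, and $\int rf^\circ=0$. The definition of $\bar f(\eta+y)$ reads
\begin{equation}\label{kap}
\int_B\pi(x,y)\big(f^\circ(x)+\kappa(y)\big)dx=0,\quad\text{that is,}\quad\kappa(y)\int_B\pi(x,y)dx=r(y)\,K*(rf^\circ)(y).
\end{equation}
By \eqref{ruelle}, and since $K(Lx)\to0$ for $x\ne0$, the second limit in \eqref{lln} also holds for $\tilde\rho$.

\textbf{Step 2: the corrections are small.} We claim that
\begin{equation}\label{eps}
\varepsilon_N:=L^{-2d}\,\E_2\iint_{B^2}r(x)r(y)\big(|\bar f(\eta)|+|\kappa(x)|\big)dxdy\longrightarrow0 .
\end{equation}
The part of the integral that contains $\bar f$ is
\[
\E_2\Big[\Big|\int rf\Big|\int_Br\Big]\le\Big(\iint\tilde\rho\,f\otimes f\Big)^{1/2}\Big(\iint_{B^2}\tilde\rho\Big)^{1/2}=o(L^{2d}),
\]
because $\int\nu=0$. For the other part, write $r(x)r(y)=\pi(x,y)+K(x-y)r(x)r(y)$. By \eqref{kap}, $\iint_{B^2}\pi|\kappa(x)|=\int_Br\,|K*(rf^\circ)|$. This part is therefore at most $C\iint_{B^2}K(x-y)\tilde\rho(x,y)\le CL^{2d-s}$. This proves \eqref{eps}.

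\textbf{Step 3: the variance of $Y$.} We expand $Y^2$. The diagonal terms contribute at most $C\int_B\rho\le CL^d$. By \eqref{gnz}, the other terms contribute
\[
\E_2\iint_{B^2}\pi(x,y)\big(f^\circ(x)+\kappa(y)\big)\big(f^\circ(y)+\kappa(x)\big).
\]
By the first form of \eqref{kap}, we can drop $f^\circ(y)$ from the last factor. We then use $\iint_{B^2}\pi\kappa(x)\kappa(y)\le\iint_{B^2}\pi\kappa(x)^2$ and the second form of \eqref{kap}. This gives
\begin{align*}
\E Y^2&\le CL^d+\E_2\iint_{B^2}K(x-y)r(x)r(y)\big(f^\circ(x)+\kappa(x)\big)f^\circ(y)\\
&\le CL^d+\iint K(x-y)\tilde\rho(x,y)f(x)f(y)+C\,\E_2\iint_{B^2}K(x-y)r(x)r(y)\big(|\bar f(\eta)|+|\kappa(x)|\big).
\end{align*}
Split the last integral at $|x-y|=\epsilon L$. By \eqref{ruelle} and $K\le\beta\g$, it is at most $C(\epsilon^{d-s}+\epsilon^{-s}\varepsilon_N)L^{2d-s}$, for any $\epsilon>0$. Moreover $L^sK(L\,\cdot)\to\beta\g$ in $L^1_{\rm loc}$. Hence
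\begin{equation}\label{Y2}
\limsup L^{s-2d}\,\E Y^2\le\beta\langle\nu,\g*\nu\rangle .
\end{equation}

\textbf{Step 4: the covariance.} We have $\int_Br(x;\omega)(f(x)-\bar f(\omega))dx=0$. So \eqref{gnz} gives $\E Y=0$ and
\[
\E[YX(\varphi_L)]=\E_1\int_Br\,(f-\bar f)\varphi_L=\int\rho f\varphi_L+O(\E Q),\qquad Q:=\sum_{x\in X\cap B}|\bar f(X-x)| .
\]
Expanding $Q^2$ as in Step 3 and using \eqref{eps}, we get
\[
\E Q^2\le CL^d+C\,\E_2\iint_{B^2}\pi(x,y)|\bar f(\eta+x)|\le CL^d+C\varepsilon_NL^{2d}.
\]
Therefore $L^{-d}\E[YX(\varphi_L)]\to\langle\nu,\varphi\rangle$.

\textbf{Step 5: optimization.} For any $t$, $\Var X(\varphi_L)\ge2t\E[YX(\varphi_L)]-t^2\E Y^2$. We take $t=L^{s-d}/\beta$ and set $h=\g*\nu$. By \eqref{Y2}, Step 4 and \eqref{sob},
\[
\liminf\beta L^{-s}\Var X(\varphi_L)\ge2[h,\varphi]-[h]^2 .
\]
As $f_0$ varies, $h$ ranges over a subspace of $\Ha$. A function $\psi$ is orthogonal to this subspace exactly when $\int\psi f_0\varrho=0$ for all such $f_0$, that is, when $\psi$ is constant a.e.\ on $\Omega$. The supremum of the right-hand side is the squared norm of the projection of $\varphi$ onto the closure of the subspace. By \eqref{normO}, it equals $[\varphi]_\Omega^2$.
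\end{proof}

\section{Proof of Theorems \ref{thclt} and \ref{thgen}}\label{s6}

\subsection{Proof of Theorem \ref{thclt}}
Write $\varphi_L=\varphi((\cdot-Rz)/L)$. We first show that, for \emph{every} sequence of reweighted laws as in Lemma~\ref{blow},
\begin{equation}\label{varlim}
\beta L^{-s}\Var X(\varphi_L)\longrightarrow[\varphi]_\Omega^2 .
\end{equation}
By \eqref{up}, the square roots of both sides are seminorms bounded by $C[\varphi]$. We may thus assume $\varphi\in C_c^\infty$ when proving \eqref{varlim}.

\textbf{Step 1: lower bound.} By \eqref{ruelle}, any subsequence has a further subsequence along which $\rho(Rz+L\,\cdot)$ converges weak-$*$ to some $\varrho$. By Proposition~\ref{mean}, $\varrho\ge\delta$ a.e.\ under \ref{B1}, and $\varrho=\mu_V$ under \ref{B2}. In both cases $\{\varrho>0\}=\Omega$ up to a null set.

For bounded, compactly supported $f$ and $f'$, \eqref{L2} and \eqref{ruelle} give
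\[
\iint\rho_2\,f_L\otimes f'_L=\int\rho f_L\int\rho f'_L+O(L^d).
\]
Such products span a dense subspace of $L^1$, and $\rho_2$ is uniformly bounded. Hence \eqref{lln} holds after translation by $Rz$, and Proposition~\ref{lower} gives the lower bound in \eqref{varlim}.

\textbf{Step 2: upper bound.} Under \ref{B1}, this is \eqref{limsup}. Under \ref{B2}, let $\psi\in C_c^\infty$ be equal to a constant $c$ in a neighborhood of $\Sigma$. Outside this neighborhood, $\zeta_V\ge\epsilon$ for some $\epsilon>0$. Since $N$ is deterministic, \eqref{L2} gives
\[
\Var X(\psi_L)=\Var X(\psi_L-c)\le CNe^{-(\theta-1)\epsilon}\int e^{-\zeta_V}\longrightarrow0 .
\]
Applying \eqref{limsup} to $\varphi-\psi$, we see that the upper limit in \eqref{varlim} is at most $[\varphi-\psi]^2$.

It remains to see that these $\psi$ are dense among the elements of $\Ha$ that are constant a.e.\ on $\Sigma$. Subtracting one of them, we reduce to a function that vanishes a.e.\ on $\Sigma$. By \eqref{sob} and \eqref{markov}, multiplication by a function of $C_c^\infty$ is bounded on $\Ha$, with a norm that is invariant under dilation. So we may cut off at infinity and use a finite partition of unity. Since $\partial\Sigma$ is locally a Lipschitz graph, an arbitrarily small translation moves the support of each piece away from $\Sigma$. Mollifying gives the required approximation, and \eqref{varlim} is proved.

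\textbf{Step 3: the Laplace transform.} Let $\varphi\in\Ha$ be bounded, and set
\[
\mathcal K_N(\tau)=\log\E\exp\Big(\tau\sqrt\beta L^{-\frac s2}\big(X(\varphi_L)-\E X(\varphi_L)\big)\Big),
\]
where $X=RX_N$. Then $\mathcal K_N(0)=\mathcal K_N'(0)=0$. Moreover, $\mathcal K_N''(\tau)$ equals $\beta L^{-s}\Var X(\varphi_L)$ under the law reweighted with $f=\tau\sqrt\beta L^{-s/2}\varphi_L$. Since $s>0$, we have $|f|\le1$ for $|\tau|\le T$ and $N$ large. By \eqref{varlim} and \eqref{up}, $\mathcal K_N''\to[\varphi]_\Omega^2$ pointwise and boundedly on $[-T,T]$. Thus $\mathcal K_N(\tau)\to\frac12\tau^2[\varphi]_\Omega^2$ for all $\tau$, which implies convergence in law.

A general $\varphi\in\Ha$ is approximated by functions $\varphi'\in C_c^\infty$. By \eqref{up}, the two normalized statistics differ by at most $C[\varphi-\varphi']$ in $L^2$, uniformly in $N$. The convergence in law therefore extends to $\varphi$. \qed

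\subsection{Proof of Theorem \ref{thgen}}
We use a familiar device of statistical mechanics: the integral of a variance over the coupling constant is a difference of expectations. Fix $[t_0,t_1]\subset I$ containing $I'$ in its interior, and let
\[
v_N(t)=\beta N^{-\frac sd}\,\E^t\big[\Fl^t(\varphi)^2\big],\qquad h_t=\g*\mu_{V_t}\in\Ha .
\]

\textbf{Step 1: bounds on $v_N$.} For each $t$, the convergence of the empirical measure and \eqref{ruelle} give \eqref{lln} with $L=R$ and $\varrho=\mu_{V_t}$. Proposition~\ref{lower} holds at all temperatures, so
\begin{equation}\label{g1}
\liminf v_N(t)\ge[\varphi]_{\Omega_t}^2 .
\end{equation}
On the other hand, $\frac d{dt}\E^t\sum_i\varphi(x_i)=-Nv_N(t)$. Hence
\begin{equation}\label{g2}
\int_{t_0}^{t_1}v_N\,dt\longrightarrow\int\varphi\,d(\mu_{V_{t_0}}-\mu_{V_{t_1}})=[\varphi,h_{t_0}-h_{t_1}] .
\end{equation}

\textbf{Step 2: the derivative of $h_t$.} The Euler--Lagrange conditions imply $\int(\zeta_{V_t}-\zeta_{V_{t'}})d(\mu_{V_t}-\mu_{V_{t'}})\le0$, that is,
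\[
[h_t-h_{t'}]^2\le-(t-t')[\varphi,h_t-h_{t'}] .
\]
So $t\mapsto h_t$ is Lipschitz with values in a Hilbert space, and it has a derivative $\dot h_t$ for a.e.\ $t$. At such a $t$ we have $[\dot h_t]^2\le D(t):=-[\varphi,\dot h_t]$.

Let $\psi\in\Ha$ be equal to $c$ a.e.\ on $\Omega_t$. By \eqref{markov}, the functions $\psi^\pm=(\psi-c)_\pm-(-c)_\pm$ belong to $\Ha$, and $\psi=\psi^+-\psi^-$. The map
\[
t'\mapsto[h_{t'},\psi^\pm]=\int(\psi-c)_\pm\,d\mu_{V_{t'}}-(-c)_\pm
\]
is minimal at $t'=t$. It follows that $[\dot h_t,\psi]=0$. Therefore $D(t)\le[\varphi]_{\Omega_t}[\dot h_t]\le[\varphi]_{\Omega_t}D(t)^{1/2}$, and so $0\le D(t)\le[\varphi]_{\Omega_t}^2$.

\textbf{Step 3: conclusion.} By \eqref{g1}, \eqref{g2} and Step 2, we have $D(t)\le[\varphi]_{\Omega_t}^2\le\liminf v_N(t)$ for a.e.\ $t$, and $\int_{t_0}^{t_1}v_N\to\int_{t_0}^{t_1}D$. Fatou's lemma shows that $D(t)=[\varphi]_{\Omega_t}^2$ a.e. Dominated convergence gives $\int_{t_0}^{t_1}(D-v_N)_+\to0$. Hence $v_N\to D$ in $L^1(t_0,t_1)$.

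The logarithmic Laplace transform in the statement vanishes at $\tau=0$, as does its first derivative. Its second derivative is $v_N(t-\tau\epsilon_N)$, where $\epsilon_N=\beta^{-1/2}N^{s/(2d)-1}\to0$. The integral in the statement is therefore at most
\[
T\int_{-T}^T\int_{I'}|v_N(t-\tau\epsilon_N)-D(t)|\,dt\,d\tau .
\]
This tends to $0$, because $v_N\to D$ in $L^1$ and translations are continuous in $L^1$. \qed

\end{document}
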